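\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\mc}{\mathcal}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\sumd}{\sideset{}{^*}\sum}
\DeclareMathOperator{\dist}{dist}

\title[Four-Point Correlation and Long Gaps]{On the Four-Point Correlation and Long Gaps in the Spectrum of Flat Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the four-point correlation of the spectrum of a two-dimensional flat torus is Poissonian on average over the shape of the torus. It follows that almost every flat torus has infinitely many spectral gaps longer than $2.418$ times the average gap. We also prove that the longest gap forced by Poisson correlations up to order $k$ is $(\frac12+o(1))k$. This settles two problems of Aistleitner, Blomer, and Radziwi\l\l.
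\end{abstract}

\maketitle

\section{Introduction}

Let $\lam=(\lam_n)_{n=1}^\infty$ be a non-decreasing sequence of real numbers with average gap $1$, that is, $\lam_N/N\to1$. Long gaps $\lam_{n+1}-\lam_n$ are hard to find directly, and one usually looks for them through correlations. For $k\ge2$ and a compactly supported Riemann integrable $f:\R^{k-1}\to\R$, put
$$R_k(\lam,f,N):=\frac1N\sumd_{i_1,\dots,i_k\le N}f(\lam_{i_2}-\lam_{i_1},\dots,\lam_{i_k}-\lam_{i_1}),$$
where, here and below, a star means that the summation variables are distinct. The $k$-point correlation is \textit{Poissonian} if $R_k(\lam,f,N)\to\int f$ for every such $f$. It is enough to test indicator functions of boxes.

A basic example is the spectrum of a flat torus. For $z=x+iy$ in the upper half-plane $\HH$, let
$$Q_z(m,n):=\frac{\pi}{2y}|mz+n|^2,$$
and let $\lam(z)=(\lam_n(z))_n$ list the values of $Q_z$ on $(\Z^2\setminus\{0\})/\pm$ in order. This is the Laplace spectrum of $\mathbb C/(\Z z+\Z)$, with the trivial double multiplicity removed, scaled so that $\lam_N(z)=N+O(\sqrt N)$ locally uniformly in $z$. The Berry--Tabor conjecture \cite{bt} predicts that all correlations of $\lam(z)$ are Poissonian for almost every $z$ with respect to $d\mu=y^{-2}dx\,dy$. This would imply that the gaps are unbounded.

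Sarnak \cite{sarnak} proved the case $k=2$. Eskin, Margulis, and Mozes \cite{emm2} proved it under an explicit Diophantine condition, and Lindenstrauss, Mohammadi, and Wang \cite{lmw} obtained a rate. VanderKam \cite{vanderkam} treated the $k$-point correlation for tori of dimension at least $2k$; see \cite{kmw} for recent work in dimension three. In dimension two, the best result on higher correlations is due to Aistleitner, Blomer, and Radziwi\l\l\ \cite{abr}. They proved that the triple correlation is Poissonian on average over $z$, and deduced that almost every torus has infinitely many gaps longer than $2.006$.

For general sequences, let $\nu_k$ be the infimum of $\limsup_n(\lam_{n+1}-\lam_n)$ over increasing sequences with average gap $1$ whose correlations of orders $2,\dots,k$ are Poissonian. It is shown in \cite{abr} that $\frac32\le\nu_2\le2$, and Altman and Chase \cite{ac} raised the lower bound to $\frac32+10^{-9}$. Two problems were left open in the closing remarks of the introduction to \cite{abr}.

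\begin{question}
Can the four-point correlation of flat tori be evaluated on average? Can a sequence with Poissonian pair and triple correlations have bounded gaps?
\end{question}

Our main theorem answers the first.

\begin{theorem}\label{main}
Let $\mc B\subset\HH$ be a compact rectangle, let $k\in\{2,3,4\}$, and let $f:\R^{k-1}\to\R$ be compactly supported and Riemann integrable. Then
$$\lim_{N\to\infty}\int_{\mc B}R_k(\lam(z),f,N)\,d\mu(z)=\mu(\mc B)\int f.$$
\end{theorem}

The new case is $k=4$. For smooth weights we obtain the error term $O(N^{-1/6+\ep})$; see Proposition \ref{smooth}. The theorem has the following consequence for individual tori.

\begin{theorem}\label{gaps}
For almost every $z\in\HH$, we have $\lam_{n+1}(z)-\lam_n(z)>2.418$ for infinitely many $n$.
\end{theorem}

The answer to the second question is yes, for correlations up to any order, and we determine the smallest possible bound asymptotically.

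\begin{theorem}\label{nuk}
For all sufficiently large $k$,
$$\Big\lfloor\frac{k+1}2\Big\rfloor\le\nu_k\le\frac k2+4\sqrt{k\log k}.$$
In particular, $\nu_k$ is finite for every $k$, and $\nu_k\sim k/2$.
\end{theorem}

The lower bound is essentially a computation of Selberg \cite{selberg}, so the content of Theorem \ref{nuk} is the upper bound. Theorem \ref{main} is an averaged statement: we do not prove convergence for almost every $z$, nor that the gaps of almost every torus are unbounded. By Theorem \ref{nuk}, the latter cannot be deduced from finitely many correlations alone.

\section{Motivation and Proof Sketch of Theorem \ref{main}}

We ignore smooth weights and degenerate ranges in this section.

The $k$-point correlation at height $R^2$ counts $k$-tuples of lattice points $(m_i,n_i)$ within $1/R$ of an ellipse of size $R$. The ellipse depends on three parameters: $x$, $y$, and its size, which we call $\sigma$. For $k\le3$, a typical tuple lies near some ellipse of the family. For $k=4$ only a proportion $R^{-2}$ of the tuples do, and it is this thin counting problem that is identified as the obstacle in \cite{abr}.

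Our approach is to keep $m=(m_1,\dots,m_k)$ fixed and to apply Poisson summation to the $n_i$ only. This gives an expression of the shape
$$R^{-k}\sum_{|m|\le R}\sum_{|w|\le R}\iiint e\big(x\,m\cdot w-y\phi_w(\sigma)\big)\,dx\,dy\,d\sigma,\qquad \phi_w(\sigma)=\sum_iw_i\sqrt{R^2\sigma-m_i^2},$$
in which $w=0$ is the Poisson main term. The phase is linear in both $x$ and $y$. The $x$-integral restricts $w$ to the lattice $m^\perp$, leaving $R^{k-2}$ frequencies. The $\sigma$-integral saves a factor $R$ by stationary phase. The $y$-integral then forces the stationary value to be $O(1)$, which should happen for a proportion $R^{-2}$ of the $w$. So we expect the frequencies $w\ne0$ to contribute $R^{k-5}$, even when estimated in absolute value.

For $k=4$ there is a factor $R$ to spare, and an imperfect upper bound for the number of surviving frequencies suffices. They are the points of the rank three lattice $m^\perp$ near the cone $\{w:\phi_w(\sigma)=\phi_w'(\sigma)=0\text{ for some }\sigma\}$. We need to show that there are $O(R^{1-c})$ of them, and we show that there are typically $O(R^{2/3+\ep})$. This is a problem about rational points near a plane curve, as in \cite{huxley,vv}. However, both the lattice and the curve vary with $m$, and both degenerate when the $m_i$ cluster. We get the required uniformity by adapting the system of integral inequalities of Eskin, Margulis, and Mozes \cite{emm1}. For $k=5$ there is nothing to spare, and the method stops.

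\section{Proof of Theorem \ref{main}}

Write $e(u)=e^{2\pi iu}$. Implied constants may depend on $\ep>0$ and on the test functions. For a function $G$ on $\R^k$, put
$$X_G(z,t):=\sumd_{i_1,\dots,i_k}G\big(\lam_{i_1}(z)-t,\dots,\lam_{i_k}(z)-t\big).$$

\begin{proposition}\label{smooth}
Let $F\in C_c^\infty(\HH)$, $W\in C_c^\infty((0,\infty))$ and $G\in C_c^\infty(\R^4)$. For $T\ge1$,
$$\frac1T\int_\HH\int_0^\infty F(z)W(t/T)X_G(z,t)\,dt\,d\mu(z)=\int F\,d\mu\int W\int G+O(T^{-1/6+\ep}).$$
\end{proposition}

We may assume that $T$ is large. We begin by localizing the directions $[v_i]\in\mathbb P^1(\R)$ of the four lattice points $v_i=(m_i,n_i)$. For a smooth compactly supported function $\Omega$ on $\HH\times\mathbb P^1(\R)^4\times(0,\infty)$, let
$$S_\Omega:=\frac1T\int_\HH\int_0^\infty\sumd_{v_1,\dots,v_4}\Omega\big(z,[v_1],\dots,[v_4],t/T\big)\,G\big((Q_z(v_i)-t)_{i\le4}\big)\,dt\,d\mu(z),$$
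with $v_i\in(\Z^2\setminus\{0\})/\pm$. Let $S_\Omega^0$ be the same expression with the sum replaced by an integral over $(\R^2/\pm)^4$. The map $Q_z$ sends Lebesgue measure on $\R^2/\pm$ to Lebesgue measure on $(0,\infty)$, so for $\Omega=FW$ the quantity $S^0_\Omega$ is the main term in Proposition \ref{smooth}. By a partition of unity, it suffices to prove
\begin{equation}\label{local}
S_\Omega=S_\Omega^0+O(T^{-1/6+\ep})
\end{equation}
when $\Omega$ is supported in a sufficiently small neighborhood of a given point.

Call a point \textit{regular} if the four numbers $\tan\arg(m_iz+n_i)$ are finite and their sum is nonzero. We may assume that the given point is regular. Indeed, for $\gamma\in\mathrm{SL}_2(\Z)$ with bottom row $(p,q)$, the substitution $(z,v)\mapsto(\gamma z,v\gamma^{-1})$ preserves $\mu$, $\Z^2$ and $Q_z(v)$, and subtracts $\arg(pz+q)$ from all four arguments. The angles $\arg(pz+q)$ are dense, and a sum $\sum_i\tan(\vartheta_i-\vartheta)$ is strictly decreasing in $\vartheta$ between its poles.

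Choose the sign of $v_i$ so that $m_ix+n_i>0$. Put $R=\sqrt T$ and
$$t=\frac\pi2yR^2\sigma,\qquad a_i=\frac{m_i}R,\qquad b_i=\sqrt{\sigma-a_i^2},\qquad \eta_i=R(n_i+xm_i-yRb_i).$$
Then
$$Q_z(v_i)-t=\pi b_i\eta_i+\frac{\pi\eta_i^2}{2yR^2},\qquad\tan\arg(m_iz+n_i)=\frac{a_i}{b_i+\eta_i/(yR^2)}.$$
On the support of the summand, $|Q_z(v_i)-t|\ll1$, while $z$, $t/T$ and the directions are close to fixed values. Hence $(a,\sigma)$ lies in the interior of a small fixed compact box $\mc A\times\mc I\subset\R^4\times(0,\infty)$, throughout which
\begin{equation}\label{regular}
b_i\asymp1,\qquad\Big|\sum_{i=1}^4\frac{a_i}{b_i}\Big|\asymp1.
\end{equation}
Moreover $\eta_i\ll1$. In particular, $m_i=m_j$ forces $n_i=n_j$, so the $v_i$ are distinct exactly when the $m_i$ are.

Let $\mc M$ be the set of $m\in\Z^4\cap R\mc A$ with distinct coordinates. By \eqref{regular}, $|m|\asymp R$ on $\mc M$. We have shown that
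$$S_\Omega=\sum_{m\in\mc M}\iiint\sum_{n\in\Z^4}A(x,y,\sigma,a,\eta)\,dx\,dy\,d\sigma,\qquad S_\Omega^0=\int A,$$
where $A$ is smooth, is supported in a fixed compact set with $y\asymp1$ and $(a,\sigma)\in\mc A\times\mc I$, and has every derivative bounded independently of $R$. Let $\widehat A$ be its Fourier transform in $\eta$. Poisson summation in $n$ gives
\begin{equation}\label{poisson}
S_\Omega=R^{-4}\sum_{m\in\mc M}\sum_{w\in\Z^4}J(m,w),
\end{equation}
where, with $\phi_w(\sigma):=R\sum_iw_ib_i$,
$$J(m,w):=\iiint\widehat A\Big(x,y,\sigma,\frac mR,\frac wR\Big)\,e\big(x\,m\cdot w-y\phi_w(\sigma)\big)\,dx\,dy\,d\sigma.$$
The heart of the matter is the following estimate, which is proved in Section \ref{counting}.

\begin{proposition}\label{dual}
We have $\sum_{m\in\mc M}\sum_{w\ne0}|J(m,w)|\ll R^{11/3+\ep}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{smooth}]
The terms with $w=0$ in \eqref{poisson} form a Riemann sum for $\int A$, from which $O(R^3)$ terms are missing. They therefore give $S^0_\Omega+O(1/R)$. The other terms give $O(R^{-1/3+\ep})$ by Proposition \ref{dual}. This proves \eqref{local}.
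\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\E_T$ denote the average over $(z,t)\in\mc B\times[0,T]$. We claim that
\begin{equation}\label{sharp}
\E_TX_G\to\int G
\end{equation}
for $k\le4$ and all compactly supported Riemann integrable $G\ge0$ on $\R^k$. For $k=1$ this follows from $\lam_N\sim N$. For $k=4$, applying Proposition \ref{smooth} on dyadic intervals shows that the range $t\le\delta T$ contributes $O(\delta+1/T)$. In the remaining range we approximate $1_{\mc B}$, $1_{[\delta,1]}$ and $G$ from above and below by smooth functions.

For the other two cases, let $L\ge1$ and $N_L:=\#\{i:t<\lam_i(z)\le t+L\}$. The cases $k=1,4$ and H\"older's inequality give $\E_TN_L\to L$ and $\limsup_T\E_TN_L^4\le L^4+O(L^3)$. Since $(u-1)^4\le u^4-1-4(u-1)$ for $u\ge0$, we get
$$\limsup_{T\to\infty}\E_T(N_L/L-1)^4\ll1/L.$$
If $k\le3$, then $\E_TX_G^{4/3}\ll1$, and $X_GN_L=X_{G\otimes1_{(0,L]}}+O(X_G)$. By H\"older's inequality again,
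$$\limsup_{T\to\infty}\Big|\E_TX_G-\frac1L\E_TX_{G\otimes1_{(0,L]}}\Big|\ll L^{-1/4}.$$
Letting $L\to\infty$ gives \eqref{sharp} for $k=3$, and then for $k=2$.

Finally, assume as we may that $f\ge0$, and take $G(u)=1_{(0,1]}(u_1)f(u_2-u_1,\dots,u_k-u_1)$. Since $\lam_N(z)\sim N$ uniformly on $\mc B$, for fixed $\delta>0$ and large $N$ we have
$$\int_0^{(1-\delta)N}X_G\,dt\le NR_k(\lam(z),f,N)\le\int_0^{(1+\delta)N}X_G\,dt+O(1).$$
The theorem now follows from \eqref{sharp}.
\end{proof}

\section{Counting frequencies, and a proof of Proposition \ref{dual}}\label{counting}

Fix $m\in\mc M$. All estimates in this section are uniform in $m$.

We first measure how the coordinates of $a=m/R$ cluster. Number them so that $|a_1-a_2|$ is the largest distance between two of them, and so that $a_3$ is at least as far from $\{a_1,a_2\}$ as $a_4$ is. Put
$$\delta_1=|a_1-a_2|,\qquad\delta_2=\dist(a_3,\{a_1,a_2\}),\qquad\delta_3=\dist(a_4,\{a_1,a_2,a_3\}),$$
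$$s_0=1,\qquad s_1=\delta_1,\qquad s_2=\delta_1\delta_2,\qquad s_3=\prod_{i\le3}|a_4-a_i|.$$
The three distances defining $s_3$ are at most $\delta_1$. In increasing order, the first equals $\delta_3$, the second is at least $\delta_2/2$, and the third is at least $\delta_1/2$. Thus
\begin{equation}\label{s3}
R^{-1}\le\delta_3\le\delta_2\le\delta_1\ll1,\qquad\delta_1\delta_2\delta_3\ll s_3\le\delta_1^2\delta_3.
\end{equation}
For $\sigma\in\mc I$, define a linear map on $\R^4$ by
$$\M_\sigma w:=\big(m\cdot w,\ \phi_w(\sigma),\ \phi'_w(\sigma),\ \phi''_w(\sigma)\big).$$

\begin{lemma}\label{structure}
The following hold for $\sigma\in\mc I$ and $w\in\R^4$.
\begin{enumerate}
\item For each $j$, we have $\phi_w^{(j)}(\sigma)=g_j(\sigma)\cdot\M_\sigma w$, where $g_j:\mc I\to\R^4$ is continuous, independent of $w$, and $O_j(1)$.
\item The singular values of $\M_\sigma$ are comparable to $Rs_0,Rs_1,Rs_2,Rs_3$.
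\item $|\phi_w''(\sigma)|\ll|m\cdot w|+|\phi_w(\sigma)|+|\phi_w'(\sigma)|+Rs_3|w|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c_i=a_i/b_i$, so that $|c_i-c_j|\asymp|a_i-a_j|$. For a polynomial $p(c)$, let $\ell(p)=R\sum_iw_ib_ip(c_i)$. Since $b_i^{-2}=(1+c_i^2)/\sigma$,
$$m\cdot w=\ell(c),\qquad\phi_w^{(j)}(\sigma)=j!\binom{1/2}{j}\sigma^{-j}\,\ell\big((1+c^2)^j\big).$$
Let $\omega_j(c)=\prod_{i\le j}(c-c_i)$. The functional $\ell$ vanishes on multiples of $\omega_4$, and by \eqref{regular} the coefficient of $c^3$ in $\omega_4$ has absolute value $\asymp1$. Hence the three vectors
$$\M_\sigma w,\qquad\big(\ell(c^j)\big)_{0\le j\le3},\qquad\big(\ell(\omega_j)\big)_{0\le j\le3}$$
are related by bounded matrices with bounded inverses. Reducing $(1+c^2)^j$ modulo $\omega_4$ gives (1).

Next, $\ell(\omega_j)=Rs_j\sum_iU_{ji}w_i$ with $U_{ji}=b_i\omega_j(c_i)/s_j$. By our numbering, $U$ is a triangular matrix with bounded entries, whose diagonal entries $U_{j,j+1}$ have absolute value $\asymp1$. This gives (2). Finally, $\ell(1),\ell(c),\ell(c^2)$ are bounded combinations of the first three coordinates of $\M_\sigma w$, and $\ell(\omega_3)\ll Rs_3|w|$. This gives (3).
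\end{proof}

Put $K=R^\ep$. Call a quantity \textit{negligible} if it is $O(R^{-100})$. By the decay of $\widehat A$ and integration by parts in $x$, the total contribution of those $w$ which violate
\begin{equation}\label{range}
|w|\le KR,\qquad|m\cdot w|\le K
\end{equation}
is negligible. For nonzero $w\in\Z^4$ satisfying \eqref{range}, define
$$P_w:=K+\max_{\sigma\in\mc I}|\M_\sigma w|,\qquad E_w:=\big\{\sigma\in\mc I:|\phi_w(\sigma)|\le K,\ |\phi_w'(\sigma)|\le2K\sqrt{P_w}\big\}.$$
By Lemma \ref{structure}(1) and Gr\"onwall's inequality, $P_w\asymp K+|\M_\sigma w|$ for every $\sigma\in\mc I$, and $\phi_w^{(j)}\ll_jP_w$. Call $w$ \textit{resonant} if $E_w$ is nonempty.

\begin{lemma}\label{stationary}
If $w$ is not resonant, then $J(m,w)$ is negligible. If $w$ is resonant, then
$$J(m,w)\ll KP_w^{-1/2}\qquad\text{and}\qquad Rs_3\ll P_w\ll K^2(1+R^2s_3).$$
\end{lemma}

\begin{proof}
Drop the subscript $w$. Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and split $J$ using the cutoff $\chi(\phi'(\sigma)/(K\sqrt P))$. In the part containing $1-\chi$, substitute $\sigma=u/\sqrt P$. As a function of $u$, the phase has first derivative $\gg K$ in absolute value and bounded higher derivatives, and the amplitude has bounded derivatives. Repeated integration by parts shows that this part is negligible. In the part containing $\chi$, integration by parts in $y$ shows that the $\sigma$ with $|\phi(\sigma)|>K$ make a negligible contribution. Hence $J\ll|E|+R^{-100}$.

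If $P\ll K^2$, then trivially $|E|\ll KP^{-1/2}$. If $P/K^2$ exceeds a large constant, then $|\phi''|\asymp P$ on $E$, because the other three coordinates of $\M_\sigma w$ are $O(K\sqrt P)$ there. As $\phi'''\ll P$, the set $E$ is covered by $O(1)$ intervals on which $|\phi''|\asymp P$. So again $|E|\ll KP^{-1/2}$.

The lower bound for $P$ follows from Lemma \ref{structure}(2) and $|w|\ge1$. Lemma \ref{structure}(3), applied at a point of $E$, gives $P\ll K\sqrt P+KR^2s_3$, which is the upper bound.
\end{proof}

To count the resonant frequencies we use a general lemma, whose proof is in the appendix. Let $\mc V$ be the three-dimensional space of solutions on $\mc I$ of an equation
$$\phi'''=q_0\phi+q_1\phi'+q_2\phi'',$$
where the $q_j$ are continuous and bounded by $C_0$. For $\sigma\in\mc I$ and $0<h\le1$, give $\mc V$ the Euclidean norm
$$\|\phi\|_{\sigma,h}:=\big|\big(h^{-1}\phi(\sigma),\ \phi'(\sigma),\ h\phi''(\sigma)\big)\big|.$$
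Given a lattice $\Lambda\subset\mc V$, let $d_j(\sigma,h)$ be the least covolume, in this norm, of a sublattice of rank $j$, with $d_0=1$. Put $\alpha(\sigma,h):=\max_{0\le j\le3}d_j(\sigma,h)^{-1}$. The standard bound in terms of successive minima gives
\begin{equation}\label{minkowski}
\#\{\phi\in\Lambda:\|\phi\|_{\sigma,h}\le r\}\ll1+(r+r^3)\,\alpha(\sigma,h).
\end{equation}
Fix a point $\sigma_0\in\mc I$.

\begin{lemma}\label{margulis}
For $0<h\le1$ we have $\int_{\mc I}\alpha(\sigma,h)\,d\sigma\ll h^{-\ep}\alpha(\sigma_0,1)$, where the constant depends only on $\ep$, $C_0$ and $\mc I$.
\end{lemma}

By Lemma \ref{structure}, the space $\mc V=\{\phi_w:w\in\R^4,\ m\cdot w=0\}$ is of the above type, with $C_0\ll1$. We take
$$\Gamma_m:=\{w\in\Z^4:m\cdot w=0\},\qquad D:=R^4s_1s_2s_3,\qquad\Lambda:=\{D^{-1/3}\phi_w:w\in\Gamma_m\},$$
and write $\alpha_m:=\alpha(\sigma_0,1)$ and $\Delta:=\delta_1^2\delta_2$.

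\begin{proposition}\label{fixedm}
If $R^2s_3\ge1$, then
$$\sum_{w\ne0}|J(m,w)|\ll K^{O(1)}\Big((Rs_3)^{-1/2}+\alpha_m\big(R^{-1/3}\Delta^{-1/6}+R^{-1}\Delta^{-1/2}\big)\Big).$$
\end{proposition}

\begin{proof}
For a power of two $P\ge1$, let $\mc N(P)$ be the number of resonant $w$ with $P\le P_w<2P$, and put $\theta=P^{1/2}D^{-1/3}$. By Lemma \ref{stationary}, only $O(\log R)$ values of $P$ occur. They satisfy $P\gg Rs_3$ and, since $s_3\le\Delta=s_1s_2$,
$$\theta\ll KRs_3^{1/2}D^{-1/3}\le KR^{-1/3}\Delta^{-1/6}.$$
So it suffices to prove
\begin{equation}\label{NP}
P^{-1/2}\mc N(P)\ll K^{O(1)}\big(P^{-1/2}+\alpha_m(\theta+\theta^3)\big).
\end{equation}
The resonant $w$ lie in $O(K)$ cosets of $\Gamma_m$. By taking differences, the number of points of a coset in a symmetric convex body is at most the number of points of $\Gamma_m$ in twice that body.

Suppose first that $P<D^{1/3}$. Each $w$ counted has $|\M_{\sigma_0}w|\le2P$, so \eqref{minkowski} gives $\mc N(P)\ll K(1+\alpha_mPD^{-1/3})$. This implies \eqref{NP}.

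Now suppose that $P\ge D^{1/3}$, and let $h=\max(D^{1/3}/P,\ P^{-1/2})\le1$. If $w$ is counted by $\mc N(P)$ and $\sigma\in\mc I$ is within $h$ of $E_w$, then Taylor's theorem and $Ph^2\ge1$ give
$$\phi_w(\sigma)\ll KPh^2,\qquad\phi_w'(\sigma)\ll KPh,\qquad\phi_w''(\sigma)\ll P.$$
For each $w$, these $\sigma$ form a set of measure $\gg h$. Therefore, by \eqref{minkowski} and Lemma \ref{margulis},
\begin{align*}
\mc N(P)&\ll\frac Kh\int_{\mc I}\#\big\{\phi\in\Lambda:\|\phi\|_{\sigma,h}\ll KPhD^{-1/3}\big\}\,d\sigma\\
&\ll K^{O(1)}h^{-1}(1+PhD^{-1/3})^3\alpha_m.
\end{align*}
If $h=D^{1/3}/P$, this is $\ll K^{O(1)}P^{1/2}\theta\alpha_m$. Otherwise $h=P^{-1/2}$ and $\theta\ge1$, and it is $\ll K^{O(1)}P^{1/2}\theta^3\alpha_m$. This proves \eqref{NP}.
\end{proof}

It remains to average $\alpha_m$. Let $e_j=e_j(m)$ be the least covolume of a rank $j$ sublattice of $\Gamma_m$ in the usual norm of $\R^4$, and put $\beta_m:=\max(1,\ R^{1/3}/e_1,\ R^{2/3}/e_2,\ R/e_3)$.

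\begin{lemma}\label{beta}
We have $\alpha_m\ll\delta_2^{-1/3}\delta_3^{-2/3}\beta_m$, and $\sum_{m\in\mc M}\beta_m^3\ll R^4\log^2R$.
\end{lemma}

\begin{proof}
The map $\M_{\sigma_0}$ multiplies $j$-dimensional volumes by at least the product of its $j$ smallest singular values. By Lemma \ref{structure}(2), at $(\sigma_0,1)$ we therefore have
$$\frac1{d_1}\ll\frac{(s_1s_2)^{1/3}}{s_3^{2/3}}\cdot\frac{R^{1/3}}{e_1},\qquad\frac1{d_2}\ll\frac{s_1^{2/3}}{(s_2s_3)^{1/3}}\cdot\frac{R^{2/3}}{e_2},\qquad\frac1{d_3}\ll\frac R{e_3}.$$
By \eqref{s3}, the two prefactors are $\ll\delta_2^{-1/3}\delta_3^{-2/3}$ and $\ll\delta_2^{-2/3}\delta_3^{-1/3}$. The first claim follows.

For the second, note that $e_3=|m|/\gcd(m)$, so $\sum_m(R/e_3)^3\ll\sum_{g\ll R}g^3(R/g)^4\ll R^4\log R$. Minkowski's theorem gives $e_1\ll R^{1/3}$ and $e_2\ll R^{2/3}$. If a primitive sublattice of $\Z^4$ has rank $j\le2$ and covolume $e\ll R$, then its orthogonal lattice has rank $4-j$, covolume $e$, and successive minima $O(R)$. The latter lattice thus contains $O(R^{4-j}/e)$ elements of $\mc M$. A sublattice attaining $e_j$ is primitive, and has a basis whose lengths have product $\asymp e_j$. Summing over such bases, we get
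$$\sum_m\frac R{e_1^3}\ll R^4\sum_{0<|w|\ll R}\frac1{|w|^4},\qquad\sum_m\frac{R^2}{e_2^3}\ll R^4\sum_{0<|w|,|w'|\ll R}\frac1{|w|^4|w'|^4},$$
where $w,w'\in\Z^4$. Both are $O(R^4\log^2R)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dual}]
Divide $\mc M$ into $O(\log^3R)$ classes according to the dyadic sizes of $\delta_1,\delta_2,\delta_3$. A class has $O(R^4\delta_1\delta_2\delta_3)$ elements. By Lemma \ref{beta} and H\"older's inequality, the sum of $\alpha_m$ over a class is
$$\ll\delta_2^{-1/3}\delta_3^{-2/3}\,(R^4\delta_1\delta_2\delta_3)^{2/3}(R^4\log^2R)^{1/3}\ll KR^4\Delta^{1/3}.$$
By Proposition \ref{fixedm} and \eqref{s3}, the $m$ in the class with $R^2s_3\ge1$ therefore contribute
$$\ll K^{O(1)}R^4\big(R^{-1/2}+R^{-1/3}\Delta^{1/6}+R^{-1}\Delta^{-1/6}\big)\ll K^{O(1)}R^{11/3},$$
since $R^{-3}\le\Delta\ll1$.

Now suppose that $R^2s_3<1$. Then $\delta_1\delta_2\delta_3\ll R^{-2}$, and so $\delta_3\ll R^{-2/3}$. Each resonant $w$ has $|\M_{\sigma_0}w|\ll K^2$ and $|w|\le KR$. By Lemma \ref{structure}(2), these $w$ lie in a rectangular box with sides $O(K^2)$, $O(K^2)$, $O(K^2/(Rs_2))$ and $O(KR)$. Their number is thus $\ll K^{O(1)}R(1+1/(R\delta_1\delta_2))$. Using $J\ll1$, such $m$ contribute
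$$\ll K^{O(1)}(R^5\delta_1\delta_2\delta_3+R^4\delta_3)\ll K^{O(1)}R^{10/3}$$
per class. Since $\ep$ is arbitrary, the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{gaps}}

We consider pairs $\lam_i<\lam_j$ at distance $s$ with $r$ points between them, and detect consecutive pairs with polynomials of degree at most two in $r$. Let $s_*=2.418$, and for $s>0$ put
$$\Psi(s,r):=(s-1)\cdot\begin{cases}1-r,&s\le1,\\ (r-2)(r-3)/6,&1<s\le2,\\ (r-3)(r-4)/12,&2<s\le s_*,\\0,&s>s_*.\end{cases}$$
Then $\Psi(s,r)\ge0$ for integers $r\ge1$, and $\Psi(s,0)=(s-1)1_{s\le s_*}$. Discard the null set of $z$ for which $\lam(z)$ has a repeated term. With $g_n=\lam_{n+1}-\lam_n$, we get
\begin{equation}\label{YN}
Y_N(z):=\frac1N\sum_{i<j\le N}\Psi(\lam_j-\lam_i,\,j-i-1)\ge\frac1N\sum_{n<N}(g_n-1)1_{g_n\le s_*}\ge-1.
\end{equation}
The quantities $r$ and $r(r-1)$ count points, and ordered pairs of distinct points, between $\lam_i$ and $\lam_j$. So $Y_N$ is a sum of correlations of orders $2$, $3$ and $4$. By Theorem \ref{main}, $\int_{\mc B}Y_N\,d\mu\to\Theta\,\mu(\mc B)$, where $\Theta$ is found by replacing $r$ with $s$, replacing $r(r-1)$ with $s^2$, and integrating:
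$$\Theta=-\int_0^1(1-s)^2ds+\int_1^2\frac{(s-1)(s^2-4s+6)}6ds+\int_2^{s_*}\frac{(s-1)(s^2-6s+12)}{12}ds.$$
With $u=0.418$, this is
$$\Theta=-\frac13+\frac{13}{72}+\frac1{12}\Big(4u+u^2-\frac{u^3}3+\frac{u^4}4\Big)<-\frac{11}{72}+0.1526<0.$$
By Fatou's lemma, $\int_{\mc B}\liminf_NY_N\,d\mu\le\Theta\,\mu(\mc B)$ for every rectangle $\mc B$. Hence $\liminf_NY_N(z)\le\Theta<0$ for almost every $z$. On the other hand, if $g_n\le s_*$ for all large $n$, then \eqref{YN} and $\lam_N\sim N$ give $\liminf_NY_N(z)\ge0$. This proves Theorem \ref{gaps}. \qed

\section{Proof of Theorem \ref{nuk}}

For $L>0$, write $\varpi_n=L^n/n!$, and let $\xi$ be a Poisson random variable with mean $L$. The Charlier polynomials $C_j(n)=\sum_i\binom ji\binom ni\,i!\,(-L)^{-i}$ satisfy
\begin{equation}\label{charlier}
C_j(0)=1,\qquad\E\,C_i(\xi)C_j(\xi)=\frac{1_{i=j}}{\varpi_j},\qquad C_j(n+1)=C_j(n)-\frac jLC_{j-1}(n).
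\end{equation}

We begin with the lower bound, using Selberg's weights \cite{selberg}. Let $d=\lfloor(k-1)/2\rfloor$, let $L<d+1$, and put $q=\sum_{j\le d}(d+1-j)\varpi_jC_j$. Then $q(n+1)=\sum_{j\le d}\varpi_jC_j(n)$. Using $\E\,\xi q(\xi)^2=L\,\E\,q(\xi+1)^2$, we find
\begin{align*}
\E(1-\xi)q(\xi)^2&=\sum_{j\le d}\varpi_j\big((d+1-j)^2-L\big)\\
&=(d+1-L)L\varpi_d+(d+1-L)^2\sum_{j\le d}\varpi_j>0.
\end{align*}
The second equality follows from the telescoping sums $\sum_{j\le d}\varpi_j(L-j)=L\varpi_d$ and $\sum_{j\le d}\varpi_j((L-j)^2-L)=L\varpi_d(L-d-1)$. If $\lam$ has Poissonian correlations up to order $k$, then the first $k$ moments of $\#\{i:t<\lam_i\le t+L\}$, averaged over $t\in[0,T]$, tend to those of $\xi$. Since $(1-n)q(n)^2\le0$ for $n\ge1$, this count vanishes for arbitrarily large $t$. Hence $\nu_k\ge d+1$.

For the upper bound, let $k$ be large, $L=k/2+4\sqrt{k\log k}$, and $M=11k$. Filling independent intervals of length about $k/2$ would leave gaps of length about $k$. Instead we start from a Poisson process and repair each long gap by inserting points with \textit{signed} weights. These weights are so small that the result turns out to be a probability measure.

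The weights come from the following lemma. It is a quantitative form of the fact that $k/2$ is asymptotically the threshold in Selberg's model problem, for which see Brady \cite{brady}. The idea of comparing an extremal polynomial with a square through its roots appears there and in \cite{pyy}.

\begin{lemma}\label{weights}
There are real numbers $f_1,\dots,f_M$ with $|f_n|\le1/(8M^2)$ such that $\sum_{n=1}^Mf_n\varpi_np(n)=p(0)$ for every polynomial $p$ of degree at most $k$.
\end{lemma}

\begin{proof}
Let $S$ be the minimum of $\sum_{n=1}^M\varpi_n|p(n)|$ subject to $\deg p\le k$ and $p(0)=1$. By the Hahn--Banach theorem, it suffices to show that $S\ge8M^2$. The function being minimized is piecewise linear on a $k$-dimensional affine space, so the minimum is attained at a vertex: $p(x)=\prod_{i\le k}(1-x/r_i)$ with integers $1\le r_1<\dots<r_k\le M$.

Let $Z$ be the set of non-roots in $\{0,\dots,M\}$. For $0\le n\le M$, put
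$$u(n):=\varpi_n\frac{\prod_{r_i\ne n}|n-r_i|}{\prod_ir_i}=\frac{L^n(M-n)!}{\prod_ir_i\prod_{j\in Z\setminus\{n\}}|n-j|}.$$
By the first expression, $u\le1+S$ on $Z$. By the second, $u$ is log-convex on each run of consecutive roots, so its maximum on the run is at an end. The second expression also shows that $u(n)$ and $u(n+1)$ differ by a factor $O(k^2)$, on comparing with telescoping products. A run meeting $[1,10k]$ has an element of $Z$ on each side. Hence $u(n)\ll k^2(1+S)$ for all $n\le10k$.

Let $d=\lfloor k/2\rfloor$ and $q(x)=\prod_{i\le d}(1-x/r_{2i})$. Given $n\le10k$ with $q(n)\ne0$, match each $r_{2i}$ with its neighboring root on the side away from $n$. This is injective, and fails for at most one $i$. As also $\prod_{i\text{ odd}}r_i\le M\prod_{i\text{ even}}r_i$, we get $\varpi_nq(n)^2\le M^2u(n)$. For $n>10k$ we use $q(n)^2\le\binom{n+k}k\le2^{n+k}$ and $\varpi_n\le(e/10)^n$. Altogether,
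$$\sum_{n\ge0}\varpi_nq(n)^2\ll k^5(1+S).$$
On the other hand, expand $q$ in Charlier polynomials. By $q(0)=1$, \eqref{charlier} and Cauchy--Schwarz, $\E\,q(\xi)^2\ge1/\sum_{j\le d}\varpi_j$. The Chernoff bound now gives
$$\sum_{n\ge0}\varpi_nq(n)^2\ge\frac1{\mathbb P(\xi\le d)}\ge e^{(L-d)^2/(2L)}\ge k^8.$$
Thus $S\gg k^3$, which suffices.
\end{proof}

For a finite set $Y\subset(0,B]$, call a point $a\in Y\cup\{0\}$ \textit{bad} if $a+L\le B$ and $Y\cap(a,a+L]=\emptyset$. Call $Y$ \textit{good} if no point is bad.

\begin{proposition}\label{block}
For every $B>0$ there is a random good set $Y\subset(0,B]$ whose correlation functions of orders $1,\dots,k$ are identically $1$. Its law has density at most $3^{|Y|}$ with respect to the Poisson process of intensity $1$.
\end{proposition}

\begin{proof}
Define a linear operator $\mc T$ on signed measures on finite subsets of $(0,B]$ as follows. If $X$ is good, then $\mc T$ fixes the point mass at $X$. Otherwise, let $a$ be the first bad point, and send the point mass at $X$ to
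$$\sum_{n=1}^Mf_n\varpi_n\operatorname{Law}\big(X\cup\{u_1,\dots,u_n\}\big),$$
where the $u_i$ are independent and uniform in $(a,a+L]$. Let $\Phi(Y)$ be the sum of a bounded measurable function over $r$-tuples of distinct points of $Y$, where $0\le r\le k$. The expectation of $\Phi(X\cup\{u_1,\dots,u_n\})$ is a polynomial in $n$ of degree at most $k$, with value $\Phi(X)$ at $n=0$. By Lemma \ref{weights}, $\mc T$ preserves the integral of $\Phi$.

Apply $\mc T^j$ to the law of the Poisson process, and let $\rho_j$ be the resulting density with respect to that law. Since $\varpi_n$ times the law of $\{u_1,\dots,u_n\}$ is Lebesgue measure on $n$-element subsets of $(a,a+L]$, the value $\rho_j(Y)$ is a sum over the histories leading to $Y$, in which an insertion of $n$ points has weight $f_n$.

Write $Y=\{y_1<\dots<y_s\}$ and $y_0=0$. After an insertion, the first bad point is not to the left of the last inserted point. So a history is a family of disjoint \textit{blocks} of consecutive indices, inserted from left to right. In particular, $|\rho_j(Y)|\le3^s$. For $j>s$, the value $\rho_j(Y)=\rho(Y)$ is independent of $j$, and vanishes unless $Y$ is good. By dominated convergence, $\rho$ has total mass $1$ and the required correlations. It remains to prove that $\rho(Y)\ge0$ for good $Y$.

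For good $Y$, a family is a history exactly when each of its blocks $\{i+1,\dots,i+n\}$ satisfies three conditions: $n\le M$; $y_{i+n}\le y_i+L\le B$; and the first later point belonging to no block, if there is one, exceeds $y_i+L$. Call a maximal run of adjacent blocks a \textit{chain}. The conditions concern each chain separately. Let $Z_i$ be the total weight of the histories whose blocks lie in $\{i,\dots,s\}$, so that $Z_{s+1}=Z_{s+2}=1$ and $Z_1=\rho(Y)$. Then
$$Z_i=Z_{i+1}+\sum_{l\ge i}\ \sum_{\substack{\text{allowed chains}\\ \text{on }\{i,\dots,l\}}}(\text{weight of the chain})\,Z_{l+2}.$$
We claim that $Z_i>0$ and $|Z_i/Z_{i+1}-1|\le1/(2M)$. The proof is the downward induction familiar from the local lemma (see \cite{ss}). Assume the claim for larger indices. A chain of $b$ blocks has length at most $bM$, and $(1-\frac1{2M})^M\ge\frac12$, so $0<Z_{l+2}\le2^bZ_{i+1}$. At most $M^b$ such chains start at $i$. Hence
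$$|Z_i-Z_{i+1}|\le\sum_{b\ge1}\Big(\frac{2M}{8M^2}\Big)^bZ_{i+1}\le\frac{Z_{i+1}}{2M}.$$
This proves the claim, and the proposition.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{nuk}]
Tile $(0,\infty)$ by consecutive intervals of lengths $B_j=\log\log(j+20)$. Place independent random sets from Proposition \ref{block} in them, and add the endpoints of the intervals. All gaps of the resulting increasing sequence are at most $L$.

Fix $2\le r\le k$ and a box $I\subset\R^{r-1}$. Let $V_j$ count the $r$-tuples of distinct points whose first point is in the $j$th interval and whose vector of differences is in $I$. For large $j$, this depends only on the sets in intervals $j-1$, $j$, $j+1$. The number of points within a fixed distance of an endpoint has bounded $k$th moment, so $\E V_j=B_j|I|+O(1)$. The bound on the density gives $\E V_j^2\le e^{O(B_j)}=(\log j)^{O(1)}$. Apply Kolmogorov's strong law to each residue class of $j$ modulo $3$. We find that almost surely
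$$\sum_{j\le J}V_j=(|I|+o(1))\sum_{j\le J}B_j$$
for all $r\le k$ and all boxes with rational vertices. The same argument for single points gives $\lam_N\sim N$. By monotonicity, the correlations of orders $2,\dots,k$ are almost surely Poissonian. Thus $\nu_k\le L$. Finiteness for small $k$ follows because $\nu_k$ is non-decreasing.
\end{proof}

\section{Appendix: Proof of Lemma \ref{margulis}}

We must show that $I(h):=\int_{\mc I}\alpha(\sigma,h)\,d\sigma$ is $O(h^{-\ep}\alpha(\sigma_0,1))$. The argument follows the scheme of \cite[Section 5]{emm1}, with a differential equation in place of the group action. Let $H\ge2$ be a constant, to be chosen at the end. Until then, implied constants do not depend on $H$.

\medskip

\textbf{Step 1}: \textit{a single sublattice.} Let $\zeta=\phi\in\mc V$ or $\zeta=\phi\wedge\psi\in\bigwedge^2\mc V$ be nonzero. In the first case, put $Y=(\phi,\phi',\phi'')$. In the second, put
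$$Y=(\phi\psi'-\phi'\psi,\ \ \phi\psi''-\phi''\psi,\ \ \phi'\psi''-\phi''\psi').$$
In both cases $\|\zeta\|_{\sigma,h}=|(h^{-1}Y_0,Y_1,hY_2)(\sigma)|$, and the differential equation gives
$$Y_0'=Y_1,\qquad Y_1'=Y_2+O(|Y_0|+|Y_1|),\qquad Y_2'=O(|Y|).$$
Fix $\tau\in\mc I$, let $\mc J=\mc I\cap[\tau-h,\tau+h]$, and normalize so that $\|\zeta\|_{\tau,h}=1$. The vector $Z(u)=(h^{-1}Y_0,Y_1,hY_2)(\tau+hu)$ satisfies the same three relations as $Y$. Thus $|Z|\asymp1$ and $|Z'|\ll1$ for $\sigma=\tau+hu\in\mc J$. Also
$$\|\zeta\|_{\sigma,h/H}\asymp H|Z_0|+|Z_1|+|Z_2|/H.$$
We can divide the range of $u$ into $O(1)$ intervals, on each of which either $|Z_0|+|Z_1|\gg1$ throughout, or $|Z_0|+|Z_1|$ is so small throughout that $|Z_2|\gg1$ and $|Z_1'|\gg1$. On an interval of the second kind, $\|\zeta\|_{\sigma,h/H}\gg|u-u_0|+1/H$ for some $u_0$. Removing the normalization, we obtain
\begin{equation}\label{onestep}
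\|\zeta\|_{\sigma,h/H}^{-1}\ll H\|\zeta\|_{\tau,h}^{-1}\quad(\sigma\in\mc J),\qquad\int_{\mc J}\|\zeta\|_{\sigma,h/H}^{-1}\,d\sigma\ll h\log H\,\|\zeta\|_{\tau,h}^{-1}.
\end{equation}

\medskip

\textbf{Step 2}: \textit{all sublattices.} The covolume $d_3(\sigma,h)$ is the absolute value of a Wronskian. It is independent of $h$, and comparable to $d_3(\sigma_0,1)$ by Abel's formula. Put $\alpha_0=1+d_3(\sigma_0,1)^{-1}$.

For $j=1,2$, let $\Lambda_j$ be a sublattice attaining $d_j(\tau,h)$, and let $\zeta_j$ be the wedge product of a basis of it. Let $\Lambda'\ne\Lambda_j$ be another primitive sublattice of rank $j$. Then $\Lambda_j\cap\Lambda'$ has rank $j-1$, and $\Lambda_j+\Lambda'$ has rank $j+1$. The standard inequality for covolumes (see \cite[Section 5]{emm1}) gives, at $(\tau,h)$,
$$\operatorname{covol}(\Lambda')^2\ge\operatorname{covol}(\Lambda_j)\operatorname{covol}(\Lambda')\ge\operatorname{covol}(\Lambda_j\cap\Lambda')\operatorname{covol}(\Lambda_j+\Lambda')\ge d_{j-1}d_{j+1}.$$
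One of $j\pm1$ is $0$ or $3$, so $\operatorname{covol}(\Lambda')^{-1}\ll\sqrt{\alpha_0\,\alpha(\tau,h)}$. By the first part of \eqref{onestep}, for $\sigma\in\mc J$ we get
$$\alpha(\sigma,h/H)\ll\alpha_0+\sum_{j=1}^2\|\zeta_j\|_{\sigma,h/H}^{-1}+H\sqrt{\alpha_0\,\alpha(\tau,h)}.$$
The last term is at most $\alpha(\tau,h)+H^2\alpha_0$. Integrate over $\sigma\in\mc J$ using the second part of \eqref{onestep}, and then over $\tau\in\mc I$. This gives
$$I(h/H)\le C\log H\cdot I(h)+CH^2\alpha_0,$$
where $C$ depends only on $C_0$ and $\mc I$.

\medskip

\textbf{Step 3}: \textit{iteration.} Choose $H$ so large that $2\le C\log H\le H^\ep$. For $1/H<h\le1$, the first part of \eqref{onestep} and Gr\"onwall's inequality give $I(h)\ll_H\alpha(\sigma_0,1)$. Also $\alpha_0\le2\alpha(\sigma_0,1)$. Iterating Step 2 gives $I(h/H^n)\ll_HH^{\ep n}\alpha(\sigma_0,1)$ for all $n\ge0$ and all such $h$, which proves the lemma. \qed

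\begin{thebibliography}{99}

\bibitem{abr} C. Aistleitner, V. Blomer, M. Radziwi\l\l. Triple correlation and long gaps in the spectrum of flat tori. J. Eur. Math. Soc. 26 (2024), 41--74; arXiv:1809.07881.

\bibitem{ac} D. Altman, Z. Chase. On the smallest gap in a sequence with Poisson pair correlations. arXiv preprint, 2022.

\bibitem{bt} M. V. Berry, M. Tabor. Level clustering in the regular spectrum. Proc. Roy. Soc. London A 356 (1977), 375--394.

\bibitem{brady} Z. Brady. Sieves and iteration rules. PhD thesis, Stanford University, 2017.

\bibitem{emm1} A. Eskin, G. Margulis, S. Mozes. Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture. Ann. of Math. 147 (1998), 93--141.

\bibitem{emm2} A. Eskin, G. Margulis, S. Mozes. Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori. Ann. of Math. 161 (2005), 679--725.

\bibitem{huxley} M. N. Huxley. The rational points close to a curve. Ann. Scuola Norm. Sup. Pisa Cl. Sci. 21 (1994), 357--375.

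\bibitem{kmw} W. Kim, J. Marklof, M. Welsh. Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for $3$-tori. arXiv:2601.03209.

\bibitem{lmw} E. Lindenstrauss, A. Mohammadi, Z. Wang. Quantitative equidistribution and the local statistics of the spectrum of a flat torus. arXiv:2305.18261.

\bibitem{pyy} R. Peled, A. Yadin, A. Yehudayoff. The maximal probability that $k$-wise independent bits are all $1$. Random Structures Algorithms 38 (2011), 502--525.

\bibitem{sarnak} P. Sarnak. Values at integers of binary quadratic forms. Harmonic analysis and number theory (Montreal 1996), CMS Conf. Proc. 21, Amer. Math. Soc., 1997, 181--203.

\bibitem{ss} A. Scott, A. Sokal. The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma. J. Stat. Phys. 118 (2005), 1151--1261.

\bibitem{selberg} A. Selberg. Lectures on sieves. Collected Papers, Vol. II, Springer, 1991.

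\bibitem{vanderkam} J. VanderKam. Correlations of eigenvalues on multi-dimensional flat tori. Comm. Math. Phys. 210 (2000), 203--223.

\bibitem{vv} R. C. Vaughan, S. Velani. Diophantine approximation on planar curves: the convergence theory. Invent. Math. 166 (2006), 103--124.

\end{thebibliography}
\end{document}
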